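\documentclass{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\out}{Out}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\isom}{Isom}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{Can $\out(F_n)$ act properly on a CAT(0) space of bounded geometry?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gersten showed that $\out(F_n)$ cannot act properly by semisimple isometries on a CAT(0) space when $n\ge4$. We allow parabolic isometries, and prove that no finite-index subgroup of $\out(F_n)$ acts properly on a CAT(0) space of bounded geometry. In particular, none is the fundamental group of a complete manifold of bounded nonpositive curvature. The same holds for $\aut(F_n)$ when $n\ge3$, and for automorphism groups of most free products with an infinite cyclic factor. The reason is that in every action on every CAT(0) space, some nonabelian free group of twists has sublinear orbits.
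\end{abstract}

\section{Introduction}

The group $\mathrm{SL}_3(\mathbb Z)$ is not a CAT(0) group, yet it acts properly on a symmetric space of nonpositive curvature. The known obstructions leave open whether $\out(F_n)$ has a comparable action. We give the answer first, and then compare it with earlier work.

All actions are by isometries. An action of $\Gamma$ on $X$ is \emph{proper} if
\[ N_x(R)=\#\{g\in\Gamma : d(x,gx)\le R\} \]
is finite for all $x$ and $R$. The space $X$ has \emph{bounded geometry} if there are $r>0$ and $P$ such that every closed ball of radius $2r$ is covered by $P$ closed balls of radius $r$.

\begin{THM}\label{A}
Let $\Gamma$ be a subgroup of finite index in $\aut(F_n)$ with $n\ge3$, or in $\out(F_n)$ with $n\ge4$.
\begin{enumerate}
\item For every action of $\Gamma$ on a CAT$(0)$ space $X$ and every $x\in X$, we have $\frac1R\log N_x(R)\to\infty$ as $R\to\infty$.
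\item $\Gamma$ does not act properly on any CAT$(0)$ space of bounded geometry.
\item $\Gamma$ is not the fundamental group of a complete Riemannian manifold with sectional curvature in $[-1,0]$, whatever its dimension or volume.
\item $\Gamma$ is not isomorphic to a discrete subgroup of $\isom(X)$ for any proper CAT$(0)$ space $X$ whose isometry group is cocompact.
\item If $\Gamma\le\out(F_n)$, then Outer Space has no complete $\Gamma$-invariant CAT$(0)$ metric of bounded geometry inducing its usual topology.
\end{enumerate}
\end{THM}

\begin{proof}
The first item is proved in Section~\ref{secA}. Here we deduce the others from it.

Let $X$ be a CAT(0) space of bounded geometry. Since $X$ is geodesic, the ball $B(x,(k+1)r)$ lies in the closed $r$-neighborhood of $B(x,kr)$. By induction, $B(x,kr)$ is covered by $P^{k-1}$ balls of radius $r$. If $gx$ and $g'x$ lie in one such ball, then $d(x,g^{-1}g'x)\le2r$. Hence
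\[ N_x(kr)\le P^{k-1}N_x(2r). \]
For a proper action the right side is finite and exponential in $k$, which contradicts the first item. This proves the second.

The universal cover of a manifold as in the third item is CAT(0). It has bounded geometry by Bishop--Gromov volume comparison, and the deck group acts properly. A space as in the fourth item has bounded geometry by compactness, and discrete groups of isometries act properly on it. Finally, Outer Space is locally compact, so a complete CAT(0) metric on it is proper by the Hopf--Rinow theorem. The action of $\out(F_n)$ is properly discontinuous \cite{CV}, hence proper for such a metric.
\end{proof}

Each of the earlier obstructions restricts either the isometries or the space.
\begin{enumerate}
\item In the same ranks, Gersten's argument \cite{Gersten} excludes proper actions by semisimple isometries. Parabolic isometries escape it.
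\item Bridson \cite{Rhombic} showed that Nielsen automorphisms have translation length zero in every action of $\aut(F_n)$, $n\ge6$, on a complete CAT(0) space. This does not obstruct properness: elementary matrices behave the same way in the symmetric space of $\mathrm{SL}_n(\mathbb R)$.
\item Formanek and Procesi \cite{FP} proved that these groups are not linear. This excludes symmetric spaces, but not manifolds of variable curvature.
\item Bridson \cite{Thesis} ruled out equivariant piecewise-Euclidean and piecewise-hyperbolic CAT(0) metrics on the spine of Outer Space. Lyman \cite{Lyman} determined when such metrics exist for free products. Both results concern one cocompact complex.
\end{enumerate}

Brock and Farb \cite{BF} ask whether the moduli space of surfaces has a complete finite-volume metric of nonpositive curvature. The third item of Theorem~\ref{A} answers the bounded-curvature form of the corresponding question for $\out(F_n)$, with no assumption on volume. Whether Outer Space has a complete invariant metric of nonpositive curvature is raised in the problem list of Bridson and Vogtmann \cite{BV}. The fifth item answers this only for metrics of bounded geometry. We do not settle it without that hypothesis, and we do not treat $\out(F_3)$.

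Theorem~\ref{A} follows from a statement with no hypothesis on the CAT(0) space or on the action.

\begin{THM}\label{B}
Let $F$ and $\Lambda$ be groups, and let $\rho,\sigma\colon F\to\Lambda$ be homomorphisms with commuting images. Suppose that some $\tau\in\Lambda$ satisfies
\begin{equation}\label{rel}
\tau\rho(g)\tau^{-1}=\rho(g)\sigma(g)\qquad\text{for all }g\in F.
\end{equation}
Then for every action of $\Lambda$ on a CAT$(0)$ space $X$, every $x\in X$ and every nonempty finite set $S\subset[F,F]$,
\[ \lim_{t\to\infty}\ \frac1t\max_{s_1,\dots,s_t\in S} d\bigl(x,\sigma(s_1\cdots s_t)x\bigr)=0. \]
\end{THM}

Our strategy has a parallel in Lyman's paper \cite{Lyman}. There, two disjoint ideal edges are twisted independently by vertex groups. The resulting symmetry forces an angle of at least $\frac\pi2$ in a link, and one looks for a triangle that cannot contain the angles so forced. We use infinite vertex groups and take the link at infinity. The twists $\rho$ and $\sigma$ about two different half-edges escape in directions that make an angle of at least $\frac\pi2$. Their speeds are therefore the legs of a right triangle whose hypotenuse is at most the speed of $\rho\sigma$. By \eqref{rel} the hypotenuse is no longer than one leg, so the other leg vanishes.

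Several ingredients are due to others. Relation \eqref{rel}, and its occurrence in $\aut(F_3)$, are from Formanek and Procesi \cite{FP}. Translation lengths of commuting elements and characters of centralizers are used in \cite{Gersten,KL,Rhombic}. Such arguments control one cyclic subgroup at a time, whereas Theorem~\ref{A} needs exponentially many words to be short at once. Monod's splitting theorem \cite{Monod} separates commuting groups under a non-evanescence hypothesis, which we cannot assume. In its place we use the ergodic theorem of Karlsson and Margulis \cite{KM}.

Section~\ref{secdrift} proves a Pythagorean inequality for the speeds of commuting actions. Section~\ref{secA} deduces Theorem~\ref{A} from Theorem~\ref{B}, first for $\out(F_4)$ and then for general free products. Section~\ref{secB} proves Theorem~\ref{B}, and shows that relation \eqref{rel} by itself does not obstruct proper actions once bounded geometry is dropped.

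\section{The drift}\label{secdrift}

This section concerns the speed at which a random product of isometries leaves a basepoint. Its main result is Proposition~\ref{pyth}. Throughout, $X$ is a complete CAT(0) space. Our reference for such spaces is \cite{BH}.

\subsection{Angles and Busemann functions}

Let $r$ be a unit-speed geodesic ray with endpoint $\xi\in\partial X$. Its \emph{Busemann function} is
\[ h_\xi(z)=\lim_{u\to\infty}\bigl(d(z,r(u))-u\bigr). \]
It is $1$-Lipschitz, and it changes by an additive constant if $r$ is replaced by an asymptotic ray \cite[Chapter II.8]{BH}. So if an isometry $g$ fixes $\xi$, then $h_\xi(gz)-h_\xi(z)$ does not depend on $z$. These constants define a homomorphism from the stabilizer of $\xi$ to $\mathbb R$. In particular:
\begin{equation}\label{char}
\text{if a group fixes $\xi$, then its commutator subgroup preserves $h_\xi$.}
\end{equation}

We write $\angle_y$ for the Alexandrov angle at $y$, which satisfies the triangle inequality, and put $\angle(\xi,\eta)=\sup_y\angle_y(\xi,\eta)$. If $r$ and $r'$ are rays from a common point $x$ to $\xi$ and $\eta$, then $\angle(\xi,\eta)$ is also the supremum of the Euclidean comparison angles at $x$ between $r(u)$ and $r'(s)$ \cite[II.9.8]{BH}.

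\begin{lem}\label{angles}
Let $\xi,\eta\in\partial X$.
\begin{enumerate}
\item For distinct $y,z\in X$ we have $h_\xi(y)-h_\xi(z)\le d(y,z)\cos\angle_y(z,\xi)$.
\item If $r'$ is a ray to $\eta$, then $h_\xi(r'(s))-h_\xi(r'(0))\le -s\cos\angle(\xi,\eta)$ for all $s\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
For the first statement, let $r$ be the ray from $y$ to $\xi$, and put $D=d(y,z)$ and $\theta=\angle_y(z,\xi)$. The CAT(0) law of cosines gives
\[ d(z,r(u))^2\ge u^2+D^2-2uD\cos\theta\ge(u-D\cos\theta)^2. \]
Thus $d(z,r(u))-u\ge-D\cos\theta$. As $u\to\infty$, the left side tends to $h_\xi(z)-h_\xi(y)$.

For the second, let $r$ be the ray from $r'(0)$ to $\xi$. Comparison angles are at most $\angle(\xi,\eta)$, so
\[ d(r'(s),r(u))\le\sqrt{u^2+s^2-2us\cos\angle(\xi,\eta)}. \]
Subtract $u$ and let $u\to\infty$.
\end{proof}

\subsection{Two ergodic theorems}

Let $F$ be a group and $S\subset F$ a nonempty finite set. Let $\Omega=S^{\mathbb N}$, a compact metrizable space, with the shift map $L$. For $\omega=(s_1,s_2,\dots)$ put $w_t(\omega)=s_1\cdots s_t$. Given a homomorphism $\pi\colon F\to\isom(X)$ and a point $x\in X$, the functions
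\[ f_t(\omega)=d\bigl(x,\pi(w_t(\omega))x\bigr) \]
are continuous and satisfy $f_{t+u}\le f_t+f_u\circ L^t$.

\begin{defn}[Drift]
Let $\nu$ be an ergodic $L$-invariant probability measure on $\Omega$. By Kingman's subadditive ergodic theorem, $f_t/t$ converges $\nu$-almost everywhere to the constant $\lim_t\frac1t\int f_t\,d\nu$. We call this constant the \emph{drift} of $\pi$ and denote it by $\lambda_\nu(\pi)$.
\end{defn}

Moving $x$ changes $f_t$ by a bounded amount. Hence the drift does not depend on $x$, and it is unchanged when $\pi$ is conjugated by an isometry of $X$. We use the following special cases of two published theorems.

\begin{thm}[Karlsson--Margulis \cite{KM}]\label{km}
Suppose that $\lambda=\lambda_\nu(\pi)$ is positive. For $\nu$-almost every $\omega$ there is a unit-speed geodesic ray $r$ from $x$ such that
\[ d\bigl(\pi(w_t(\omega))x,\ r(\lambda t)\bigr)=o(t). \]
\end{thm}

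\begin{thm}[Schreiber \cite{Schreiber}]\label{unif}
We have
\[ \lim_{t\to\infty}\frac1t\max_{\omega\in\Omega}f_t(\omega)=\sup_\nu\lambda_\nu(\pi), \]
where $\nu$ ranges over the ergodic $L$-invariant probability measures on $\Omega$.
\end{thm}

Neither theorem requires $X$ to be locally compact or finite dimensional.

\subsection{Commuting actions}

If $\rho,\sigma\colon F\to\isom(X)$ have commuting images, then $g\mapsto\rho(g)\sigma(g)$ is a homomorphism, which we denote by $\rho\sigma$.

\begin{prop}\label{pyth}
Suppose that $\rho$ and $\sigma$ have commuting images and that $S\subset[F,F]$. Then for every ergodic $\nu$,
\[ \lambda_\nu(\rho\sigma)^2\ \ge\ \lambda_\nu(\rho)^2+\lambda_\nu(\sigma)^2. \]
\end{prop}

\begin{proof}
Write $\alpha=\lambda_\nu(\rho)$, $\beta=\lambda_\nu(\sigma)$ and $\gamma=\lambda_\nu(\rho\sigma)$. The triangle inequality gives $\gamma\ge|\alpha-\beta|$, which proves the claim if $\alpha$ or $\beta$ is zero. Assume that both are positive.

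Fix a sequence $\omega$ along which all three drifts are realized and for which Theorem~\ref{km} applies to both $\rho$ and $\sigma$. Write $w_t=w_t(\omega)$, and note that $w_t\in[F,F]$. We obtain rays $r$ and $r'$ from $x$ with
\begin{equation}\label{track}
d(\rho(w_t)x,r(\alpha t))=o(t),\qquad d(\sigma(w_t)x,r'(\beta t))=o(t).
\end{equation}
Let $\xi$ and $\eta$ be their endpoints, and normalize $h_\xi(x)=h_\eta(x)=0$.

\paragraph{Each action fixes the endpoint of the other.}
Let $g\in F$. Since $\sigma(g)$ commutes with $\rho(w_t)$, it moves the point $\rho(w_t)x$ by exactly $d(x,\sigma(g)x)$. By \eqref{track},
\[ d\bigl(\sigma(g)r(\alpha t),\,r(\alpha t)\bigr)=o(t). \]
The function $u\mapsto d(\sigma(g)r(u),r(u))$ is convex. A convex function on $[0,\infty)$ that is sublinear along an unbounded sequence is nonincreasing. So the rays $\sigma(g)r$ and $r$ are asymptotic, and $\sigma(F)$ fixes $\xi$. Symmetrically, $\rho(F)$ fixes $\eta$. By \eqref{char}, for all $t$ and all $z\in X$,
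\begin{equation}\label{inv}
h_\xi(\sigma(w_t)z)=h_\xi(z),\qquad h_\eta(\rho(w_t)z)=h_\eta(z).
\end{equation}

\paragraph{The angle is at least $\frac\pi2$.}
By \eqref{inv} we have $h_\xi(\sigma(w_t)x)=0$. Since $h_\xi$ is $1$-Lipschitz, \eqref{track} gives $h_\xi(r'(\beta t))=o(t)$. The second part of Lemma~\ref{angles} gives
\[ h_\xi(r'(\beta t))\le-\beta t\cos\angle(\xi,\eta). \]
Hence $\cos\angle(\xi,\eta)\le0$, that is, $\angle(\xi,\eta)\ge\frac\pi2$.

\paragraph{The product moves toward both endpoints.}
Put $z_t=\rho(w_t)\sigma(w_t)x=\sigma(w_t)\rho(w_t)x$. From \eqref{inv} and \eqref{track},
\begin{align*}
h_\xi(z_t)&=h_\xi(\rho(w_t)x)=-\alpha t+o(t),\\
h_\eta(z_t)&=h_\eta(\sigma(w_t)x)=-\beta t+o(t).
\end{align*}
Busemann functions are $1$-Lipschitz, so $\gamma\ge\max(\alpha,\beta)>0$.

Given $\varepsilon>0$, choose $y\in X$ with $\angle_y(\xi,\eta)\ge\frac\pi2-\varepsilon$. We have $d(y,z_t)=\gamma t+o(t)$, so the first part of Lemma~\ref{angles} yields
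\[ \cos\angle_y(z_t,\xi)\ge\frac\alpha\gamma-o(1),\qquad \cos\angle_y(z_t,\eta)\ge\frac\beta\gamma-o(1). \]
Apply the triangle inequality for angles at $y$ and let $t\to\infty$. We obtain
\[ \frac\pi2-\varepsilon\le\arccos\frac\alpha\gamma+\arccos\frac\beta\gamma. \]
As $\varepsilon$ was arbitrary, $\arccos(\alpha/\gamma)\ge\arcsin(\beta/\gamma)$. Taking cosines gives $\alpha/\gamma\le\sqrt{1-\beta^2/\gamma^2}$, which is the required inequality.
\end{proof}

\section{The proof of Theorem~\ref{A}}\label{secA}

In this section we assume Theorem~\ref{B} and prove the first item of Theorem~\ref{A}. We begin with a criterion that also takes care of finite-index subgroups.

\begin{lem}\label{crit}
Let $F$, $\Lambda$, $\rho$, $\sigma$ and $\tau$ be as in Theorem~\ref{B}. Suppose that $\sigma$ is injective and that $F$ contains a nonabelian free group. Let $\Gamma$ have finite index in $\Lambda$. Then for every action of $\Gamma$ on a CAT$(0)$ space $X$ and every $x\in X$, we have $\frac1R\log N_x(R)\to\infty$.
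\end{lem}

\begin{proof}
We induce the action to $\Lambda$. Let $Y$ be the set of maps $f\colon\Lambda\to X$ with $f(gk)=gf(k)$ for all $g\in\Gamma$ and $k\in\Lambda$. Give it the metric
\[ d(f,f')^2=\sum_{\Gamma k\in\Gamma\backslash\Lambda}d(f(k),f'(k))^2. \]
Then $Y$ is a finite product of copies of $X$, so it is CAT(0). The group $\Lambda$ acts on $Y$ by $(k'\cdot f)(k)=f(kk')$. Evaluation at $1$ is a $\Gamma$-equivariant $1$-Lipschitz surjection $Y\to X$. Choose $f\in Y$ with $f(1)=x$. Then $d(x,gx)\le d(f,g\cdot f)$ for all $g\in\Gamma$.

The group $[F,F]$ contains a nonabelian free group, and hence so does its finite-index subgroup $[F,F]\cap\sigma^{-1}(\Gamma)$. Let $S$ consist of two elements of the latter that generate a free group of rank two. The $2^t$ products $\sigma(s_1\cdots s_t)$ with $s_i\in S$ are distinct elements of $\Gamma$.

Fix $\varepsilon>0$. By Theorem~\ref{B} applied to $Y$, for all large $t$ each of these elements moves $x$ by at most $\varepsilon t$. So $N_x(\varepsilon t)\ge2^t$ for all large $t$. Since $N_x$ is nondecreasing,
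\[ \liminf_{R\to\infty}\frac1R\log N_x(R)\ge\frac{\log2}{\varepsilon}. \]
Now let $\varepsilon\to0$.
\end{proof}

\subsection{The case of $\out(F_4)$}

Let $F_4=\langle a,b,c,e\rangle$ and $F=\langle a,b\rangle$. For $g\in F$, define automorphisms that are the identity on $F$ by
\[
\rho(g)\begin{cases}c\mapsto cg\\ e\mapsto e\end{cases}\qquad
\sigma(g)\begin{cases}c\mapsto c\\ e\mapsto g^{-1}eg\end{cases}\qquad
\tau\begin{cases}c\mapsto c\\ e\mapsto cec^{-1}.\end{cases}
\]
Automorphisms are composed as functions. With this convention $\rho$ and $\sigma$ are homomorphisms, and their images commute.

Both $\rho(g)\sigma(g)\tau$ and $\tau\rho(g)$ are the identity on $F$ and send $c$ to $cg$. The first sends $e$ to
\[ (cg)(g^{-1}eg)(cg)^{-1}=cec^{-1}, \]
and so does the second. Thus \eqref{rel} holds. If $\sigma(g)$ is inner, it is conjugation by an element centralizing $F*\langle c\rangle$. That element is trivial, so $g=1$. Hence $\sigma$ remains injective in $\out(F_4)$, and Lemma~\ref{crit} applies.

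To compare with \cite{Lyman}, consider the graph of groups with a vertex carrying $F$, a loop $c$ at that vertex, and an edge leading to a vertex carrying $\langle e\rangle$. Then $\rho$ and $\sigma$ twist two different half-edges at the first vertex, and $\rho\sigma$ twists the ideal edge containing both. That ideal edge is nonseparating, as the loop is, and $\tau$ carries one twist to the other.

\subsection{The general case}

The following proposition contains the first item of Theorem~\ref{A} as the case $m=0$.

\begin{prop}\label{general}
Let $G=A_1*\cdots*A_m*F_k$, where the $A_i$ are nontrivial groups and $k\ge1$. Let $\Lambda$ be one of the following.
\begin{enumerate}
\item $\aut(G)$, where $m+k\ge3$ and $G\not\cong C_2*C_2*\mathbb Z$.
\item $\out(G)$, where $m+k\ge4$ and $G\not\cong C_2*C_2*C_2*\mathbb Z$.
\item The subgroup of either of these that acts trivially on the abelianization of $G$.
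\end{enumerate}
Then the first four items of Theorem~\ref{A} hold for every finite-index subgroup of $\Lambda$.
\end{prop}

\begin{proof}
The deductions in the introduction used nothing about the group, so it is enough to verify the hypotheses of Lemma~\ref{crit}. Recall that a free product of at least two nontrivial groups contains a nonabelian free group unless it is $C_2*C_2$.

\paragraph{Automorphisms.}
Write $G=F*\langle c\rangle$. By hypothesis, $F$ contains a nonabelian free group. Let $\rho(g)$ be the identity on $F$ and send $c$ to $cg$. Write $\ad(y)$ for the inner automorphism $z\mapsto yzy^{-1}$, and put $\sigma(g)=\ad(g)$ and $\tau=\ad(c^{-1})$.

For any automorphism $\phi$ we have $\phi\ad(y)\phi^{-1}=\ad(\phi(y))$. Since $\rho(F)$ fixes $F$ pointwise, it commutes with $\sigma(F)$. The same identity gives
\[ \tau\rho(g)\tau^{-1}=\ad(c^{-1})\ad(cg)\rho(g)=\sigma(g)\rho(g), \]
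which is \eqref{rel}. The map $\sigma$ is injective because $G$ has trivial center.

\paragraph{Outer automorphisms.}
Remove one infinite cyclic factor $\langle c\rangle$, leaving at least three factors. If exactly three remain, then not all of them are $C_2$. We can therefore write $G=F*\langle c\rangle*B$, where $B$ is nontrivial and $F$ contains a nonabelian free group.

Define $\rho$, $\sigma$ and $\tau$ by the formulas used for $F_4$, with $e$ ranging over $B$. The verification of \eqref{rel} is unchanged. So is the proof that $\sigma$ is injective in $\out(G)$, since $F*\langle c\rangle$ has trivial centralizer in $G$.

\paragraph{Trivial action on the abelianization.}
In both constructions, $\tau$ and $\sigma(g)$ act trivially on the abelianization of $G$. So does $\rho(g)$ when $g\in[F,F]$. Replace $F$ by $[F,F]$, which again contains a nonabelian free group. This use of the commutator subgroup follows \cite{BM}.
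\end{proof}

This completes the proof of Theorem~\ref{A}, given Theorem~\ref{B}.

The bound $m+k\ge4$ for $\out(G)$ cannot be lowered in general. Lyman \cite{Lyman} proves that $\out(A_1*A_2*\mathbb Z)$ acts geometrically on a CAT(0) complex when $A_1$ and $A_2$ are nontrivial finite groups. Proposition~\ref{general} also says nothing about the case $k=0$.

\section{The proof of Theorem~\ref{B}}\label{secB}

We now prove Theorem~\ref{B}. An action on a CAT(0) space extends to its metric completion, which is again CAT(0), so we may assume that $X$ is complete. Regard $\rho$ and $\sigma$ as homomorphisms to $\isom(X)$.

Let $\nu$ be an ergodic shift-invariant probability measure on $S^{\mathbb N}$. By \eqref{rel}, the homomorphisms $\rho$ and $\rho\sigma$ are conjugate by an isometry, so they have the same drift. Proposition~\ref{pyth} gives
\[ \lambda_\nu(\rho)^2=\lambda_\nu(\rho\sigma)^2\ge\lambda_\nu(\rho)^2+\lambda_\nu(\sigma)^2. \]
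Thus $\lambda_\nu(\sigma)=0$ for every ergodic $\nu$. Theorem~\ref{unif} now gives
\[ \lim_{t\to\infty}\frac1t\max_{s_1,\dots,s_t\in S}d\bigl(x,\sigma(s_1\cdots s_t)x\bigr)=0, \]
as claimed. \qed

\paragraph{The role of bounded geometry.}
We finish by showing that relation \eqref{rel} is compatible with proper actions on other CAT(0) spaces. Let $F=F_2$, and consider the Formanek--Procesi group
\[ H=\bigl\langle F\times F,\ \tau \bigm| \tau(g,1)\tau^{-1}=(g,g)\text{ for all }g\in F\bigr\rangle. \]

\begin{prop}
The group $H$ acts properly on a proper CAT$(0)$ space, but on no CAT$(0)$ space of bounded geometry.
\end{prop}

\begin{proof}
The negative statement follows from Lemma~\ref{crit} and the counting argument in the introduction.

For the positive one, let $T$ be the Cayley tree of $F$, with base vertex $o$. Consider the warped products
\[ Y=\mathbb R\times_{e^s}T,\qquad Z=\mathbb R\times_{e^s}(T\times T), \]
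in which the fiber over $s\in\mathbb R$ is scaled by $e^s$. A warped product of complete CAT(0) spaces with a positive convex warping function is CAT(0) \cite{AB}. Both spaces are proper, and $F$ and $F\times F$ act properly on $Y$ and $Z$ respectively.

Define maps $Y\to Z$ by
\[ j_1(s,p)=\bigl(s,(p,o)\bigr),\qquad j_2(s,p)=\bigl(s-\log\sqrt2,\ (p,p)\bigr). \]
They are equivariant for $g\mapsto(g,1)$ and $g\mapsto(g,g)$ respectively. They preserve lengths of paths, because the shift by $\log\sqrt2$ cancels the factor $\sqrt2$ along the diagonal. The subsets $T\times\{o\}$ and the diagonal are convex in $T\times T$, so nearest-point projection in the fibers gives $1$-Lipschitz retractions of $Z$ onto the two images. Hence $j_1$ and $j_2$ are isometric embeddings.

Form the tree of spaces for the HNN extension $H$, with vertex spaces $Z$ and edge spaces $Y\times[0,1]$ attached by $j_1$ and $j_2$. By equivariant gluing \cite[II.11.18--21]{BH}, it is a complete CAT(0) space on which $H$ acts properly discontinuously. The $(F\times F)$-translates of $j_1(Y)$ and $j_2(Y)$, indexed by cosets of the edge groups, form locally finite families in $Z$. So the tree of spaces is locally compact. It is therefore proper, and the action is proper.
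\end{proof}

Removing bounded geometry from Theorem~\ref{A} would thus require relations in $\out(F_n)$ beyond those of $H$.

\end{document}
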